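\documentclass[letterpaper]{amsart}
\usepackage[letterpaper, hmarginratio=1:1]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\EI{\mathbb{E}_{\mathcal I}}
\def\one{\mathbf{1}}
\def\eps{\varepsilon}
\def\ii{\mathrm{i}}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
\def\HS{\mathrm{HS}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\title{Delocalization and Critical Spectrum for Long-Range Random Hopping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study random operators on $\ell^2(\Z^d)$ whose hopping amplitudes are independent and of size $\sigma_{x-y}$. First, we show that they have no eigenvalues, at any strength of the disorder, if $\sigma_x\ge c|x|^{-d}$, or if $\sum_x\sigma_x=\infty$ and the potential is independent with a regular density. This establishes the delocalization criterion of Anderson and Levitov, including the critical (dipolar) exponent. Second, for Gaussian amplitudes of size $|x|^{-s}$ with $d/2<s\le d$, we show that wave packets travel a distance at least $cT^{1/(2s-d)}$ in time $T$ with positive probability, and that the spectral measure has positive dimension. Third, we show that the critical one-dimensional power-law random band matrix, with Cauchy diagonal and weak coupling, has purely singular continuous spectrum.
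\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{Introduction}

The theory of localization began with Anderson's analysis \cite{And58} of a quantum particle hopping on a lattice in a random potential. His conclusion that strong disorder stops all transport rests on a hypothesis about the range of the hopping: in dimension $d$, the amplitude of a jump of length $r$ has to decay faster than $r^{-d}$. The borderline matters physically, since the dipolar interaction in three dimensions decays exactly like $r^{-3}$.

Levitov \cite{Lev89,Lev90} argued that this hypothesis is necessary, by counting \emph{resonances}. The sites $0$ and $y$ hybridize when their energies differ by less than the amplitude $\sigma_y$ that couples them. The expected number of partners of a site is therefore comparable to $\sum_y\sigma_y$, and if this sum diverges then no amount of disorder should localize the particle. This count ignores the interaction between resonances. Its conclusion is in fact believed to fail for certain nonrandom power-law amplitudes \cite{DKSS18}.

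The standard model for these questions is the \emph{power-law random band matrix} of Mirlin, Fyodorov, Dittes, Quezada, and Seligman \cite{MFDQS96}. It has a random diagonal and independent centered off-diagonal entries of size $\lambda|x-y|^{-s}$. The predictions of \cite{Lev90,MFDQS96,ME00} are as follows; see \cite{EM08} for a review.

\begin{description}
\item[A ($s>d$)] All states are localized if $\lambda$ is small.
\item[B ($d/2<s<d$)] There are no localized states for any $\lambda>0$. Long jumps carry a wave packet to distance $T^{1/(2s-d)}$ in time $T$.
\item[C ($s=d$)] There are no localized states for any $\lambda>0$. For small $\lambda$ the states are not extended either, but \emph{critical}: they are fractal, with dimensions of order $\lambda$.
\end{description}

Prediction \textbf{C} has made this ensemble a principal model for the Anderson transition point.

For bounded amplitudes, prediction \textbf{A} follows from the fractional moment method of Aizenman and Molchanov \cite{AM93}. Toward prediction \textbf{B}, von Soosten and Warzel \cite{vSW19} proved continuity of the spectrum for a hierarchical Gaussian analog whose entries decay sufficiently slowly. Fan, Yang, and Yin \cite{FYY26} proved lower bounds on localization lengths for finite one-dimensional matrices of large bandwidth. Delocalization by resonances was established on trees by Aizenman and Warzel \cite{AW13}, and nonergodic extended states are known in mean-field models whose coupling vanishes with the dimension of the matrix; see \cite{CEH26} and references therein. We know of no earlier result that excludes point spectrum on $\Z^d$ at the critical exponent, or that proves any part of prediction \textbf{C}.

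In this paper we prove that there are no eigenvalues whenever $s\le d$. This holds in every dimension, for every $\lambda>0$, for every centered amplitude distribution of finite variance, and for every stationary potential. For independent potentials with a regular density we prove the exact criterion $\sum_y\sigma_y=\infty$. For Gaussian amplitudes we obtain the transport bound in \textbf{B}, up to and including $s=d$, and we show that the spectral measure has positive dimension. Finally, for $s=d=1$ and a Cauchy potential, we show that this dimension is $O(\lambda\log(1/\lambda))$. The spectrum is then purely singular continuous for small $\lambda$.

Our approach comes from the work of Aggarwal, Lopatto, and Yau \cite{ALY} on L\'evy matrices. A row of a power-law matrix has about $h^{-d/s}$ entries larger than $h$, as does a row of a L\'evy matrix of index $\alpha=d/s$. The main idea of \cite{ALY} is to separate the entries by size, to condition on the large ones, and to treat those below $h$ as a Gaussian perturbation of variance $t\sim h^{2-\alpha}$. This perturbation regularizes the resolvent, provided that the density of states of the large entries is bounded above and below on the scale $t$. That input is supplied by an intermediate local law. The local law in turn rests on a lower bound for the imaginary part of a Schur complement, which closes at all nonzero energies when $\alpha>1$.

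Two obstacles arise on the lattice. First, we have no local law, and spatial averages of the resolvent need not concentrate. Second, at $s=d$ the hoppings of range $R$ have total variance $t\sim R^{-d}$, which is merely the level spacing in a box of side $R$. Dyson Brownian motion does not equilibrate in such a short time, and by prediction \textbf{C} full regularization should be false. We therefore ask the small entries for less, namely for a fixed amount of mixing at every scale. The argument has three parts.

1. To exclude eigenvalues, we condition on everything except one small entry. If the spectral measures at $0$ and $y$ have atoms within distance $O(\sigma_y)$, then resampling this entry hybridizes the two sites. A deterministic inequality shows that a site can be hybridized with only boundedly many others. Hence the expected number of resonances is finite, which contradicts the pigeonhole principle when $s\le d$. For the general criterion we combine this resampling with the spectral averaging of Simon and Wolff \cite{SW86}, in the spirit of \cite{AW13}.

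2. For the quantitative bounds, we extract a Gaussian component of variance $t=\lambda^2R^{d-2s}$ from the hoppings of range less than $R$. In place of Dyson Brownian motion we use a reverse Poincar\'e inequality, by which a function of this component with large gradient and bounded Hessian cannot be small. In place of a local law we use stationarity: seen from a site that carries spectral weight, the local density of states is bounded below on average by the Cauchy--Schwarz inequality. We apply this to the part of the wave packet that has escaped, and to the defect in the Schwarz--Pick inequality for a diagonal resolvent entry. The relevance of this defect to the smoothness of a measure is classical \cite{AAN99}.

3. To prove singularity, we bound the imaginary part of the Schur complement from above, on all dyadic intervals at once. This is a multiscale version of the fractional moment method \cite{AM93}, applied to blocks as in \cite{PSSS19}. Its a priori estimate comes from Lloyd's exact formula \cite{Llo69} for Cauchy potentials.

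The rest of the paper is arranged as follows. Section \ref{Results} states the theorems, and Section \ref{Proofs} deduces them from five propositions. Those propositions are proven in Sections \ref{Resonances}, \ref{Gaussian}, and \ref{Fractional}, which carry out the three parts above. Appendix \ref{SelfAdjoint} treats self-adjointness.

\section{Results}
\label{Results}

We fix an integer $d\ge1$ and write $|x|$ for the maximum norm on $\Z^d$.

\begin{definition}
\label{model}
Let $\sigma\colon\Z^d\to[0,\infty)$ be an even function with $\sigma_0=0$ and $\sum_x\sigma_x^2<\infty$. Let $\xi_{xy}=\xi_{yx}$ be independent, identically distributed real random variables with mean zero and variance one. Let $K=\{K_{xy}\}$ be a real symmetric random matrix that is independent of $\xi$, has a translation invariant law, and satisfies $\sum_{y\ne0}\E[K_{0y}^2]<\infty$. Define
\[
H_{xy}=K_{xy}+\sigma_{x-y}\,\xi_{xy},\qquad x,y\in\Z^d .
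\]
We say that $K$ is of \emph{Anderson type} if its off-diagonal entries are deterministic, and its diagonal entries $V_x=K_{xx}$ are independent with a common bounded density $\rho$.
\end{definition}

For instance, $K$ may be a potential, or the discrete Laplacian plus a potential. By Lemma \ref{esa}, $H$ almost surely defines a unique self-adjoint operator on $\ell^2(\Z^d)$. We let $\mu_x$ be its spectral measure at the vector $\delta_x$, and we abbreviate $\mu=\mu_0$.

\begin{thm}
\label{nopoint}
Almost surely $H$ has no eigenvalues, under either of the following conditions.
\begin{enumerate}
\item We have $\liminf_{|x|\to\infty}|x|^d\sigma_x>0$.
\item We have $\sum_x\sigma_x=\infty$, and $K$ is of Anderson type with $\rho$ lower semicontinuous.
\end{enumerate}
\end{thm}

The averaged probability of finding the particle beyond distance $r$ at time $T$ is
\[
\mathcal P_T(r)=\frac2T\int_0^\infty e^{-2t/T}\sum_{|x|>r}\E\Big[\big|\langle\delta_x,e^{-\ii tH}\delta_0\rangle\big|^2\Big]\,dt .
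\]

\begin{thm}
\label{quantitative}
Suppose that $K$ is of Anderson type, that the $\xi_{xy}$ are Gaussian, and that $\sigma_x\ge\lambda|x|^{-s}$ for all $x\ne0$, where $\lambda>0$ and $d/2<s\le d$. There is a constant $c>0$ such that the following hold.
\begin{enumerate}
\item For all $T\ge1$, we have $\mathcal P_T\big(cT^{1/(2s-d)}\big)\ge c$.
\item The information dimension of $\mu$ is positive, in the sense that
\[
\liminf_{\eta\to0}\frac1{\log\eta}\,\E\bigg[\int\log\mu\big([E-\eta,E+\eta]\big)\,\mu(dE)\bigg]\ge c .
\]
\item If $s<d$, then almost surely $\mu$ vanishes on all Borel sets of Hausdorff dimension less than $2-2s/d$.
\end{enumerate}
\end{thm}

\begin{thm}
\label{singular}
There are absolute constants $\lambda_0,C>0$ with the following property. Let $d=1$ and $\sigma_x=\lambda|x|^{-1}$ for $x\neq0$, where $0<\lambda<\lambda_0$. Let $K$ be diagonal, with independent standard Cauchy entries. Then almost surely the spectrum of $H$ is purely singular continuous, and each $\mu_x$ is carried by a set of packing dimension at most $C\lambda\log(1/\lambda)$.
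\end{thm}

We add three comments. First, the exponent $d$ in Theorem \ref{nopoint} is optimal. If $\sigma_x=\lambda|x|^{-s}$ with $s>d$, the $\xi_{xy}$ are bounded, and $K$ is a potential of Anderson type, then the spectrum is pure point for small $\lambda$ by \cite{AM93}. So at strong disorder the transition occurs exactly at $s=d$, and the critical exponent belongs to the delocalized side.

Second, part (1) of Theorem \ref{nopoint} requires no regularity of any distribution. The amplitudes may be random signs, and the potential may be Bernoulli, quasiperiodic, or absent.

Third, Theorems \ref{quantitative} and \ref{singular} both apply to the critical one-dimensional model with Gaussian amplitudes and Cauchy diagonal, and they bound the dimension of its spectral measure from both sides. We do not obtain the predicted linear dependence of this dimension on $\lambda$. We also do not prove singularity for $d\ge2$ or for other potentials, nor absolute continuity for $s<d$.

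\section{Proofs of Delocalization and Criticality}
\label{Proofs}

Here we reduce the theorems of Section \ref{Results} to five propositions. We collect notation in Section \ref{Identities} and then take the three theorems in order. Unless we say otherwise, constants $c,C>0$ may depend on the law of $H$, but not on the spectral parameter.

\subsection{Resolvent Identities}
\label{Identities}

Inner products are antilinear in the first argument. For $z=E+\ii\eta$ with $\eta>0$, let $G=(H-z)^{-1}$ and $\psi=G\delta_0$. Since $H$ is real, $G_{xy}=G_{yx}$ and $G^*=\overline G$. Given $r\ge0$, we set
\begin{equation}
\label{ward}
u_x=\Im G_{xx}=\eta\sum_y|G_{xy}|^2,\qquad \ell_x=\eta\sum_{|y-x|>r}|G_{xy}|^2,
\end{equation}
where the second expression for $u_x$ is the Ward identity. If $I$ is an interval of length $\eta$, then
\begin{equation}
\label{interval}
u_0(E+\ii\eta)\ge\frac{\mu(I)}{2\eta}\qquad\text{for all }E\in I .
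\end{equation}

We call a random field $(f_x)$ \emph{covariant} if it is a function of $H$ that commutes with translations. For covariant $f\ge0$, stationarity gives $\E[|G_{0x}|^2f_x]=\E[|G_{-x,0}|^2f_0]$. Therefore
\begin{equation}
\label{transport}
\eta\,\E\Big[\sum_x|\psi(x)|^2f_x\Big]=\E[u_0f_0],\qquad
\eta\,\E\Big[\sum_{|x|>r}|\psi(x)|^2f_x\Big]=\E[\ell_0f_0].
\end{equation}

Let $G^{(x)}$ be the resolvent of $H$ with the site $x$ removed, and let $h_x=(H_{xy})_{y\ne x}$. The Schur complement formula reads
\begin{equation}
\label{schur}
G_{xx}=\frac1{H_{xx}-\Sigma_x(z)},\qquad \Sigma_x(z)=z+\langle h_x,G^{(x)}h_x\rangle,\qquad
\frac{G\delta_x}{G_{xx}}=\delta_x-G^{(x)}h_x .
\end{equation}
Suppose that $K$ is of Anderson type, and let $\E_x$ denote the expectation over $V_x$ alone. Integrating \eqref{schur} over $V_x$ gives the spectral averaging bounds
\begin{equation}
\label{wegner}
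\E_x[u_x]\le\pi\|\rho\|_\infty,\qquad \E_x\big[\mu_x(\mathcal S)\big]\le\|\rho\|_\infty|\mathcal S|,
\end{equation}
for any Borel set $\mathcal S$ that does not depend on $V_x$. In particular, a fixed real number is almost surely not an eigenvalue.

\subsection{Absence of Eigenvalues}

Fix $a,M>0$. Let $E_x$ be the smallest atom of $\mu_x$ in $[-M,M]$ with mass at least $a$, if there is one. Events that involve $E_x$ are understood to require that it exists. The following proposition is proven in Section \ref{ProofFinite}.

\begin{prop}
\label{finite}
For any $H$ as in Definition \ref{model} and any $L>0$, we have
\[
\sum_{y:\,\sigma_y>0}\P\big[|E_0-E_y|\le L\sigma_y\big]<\infty .
\]
\end{prop}

For the second part of Theorem \ref{nopoint}, let $K$ be of Anderson type. For $E\in\R$, we set $\varphi_x=\lim_{\eta\downarrow0}G\delta_x/G_{xx}$ if this limit exists in norm. We record three facts.
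\begin{enumerate}
\item[(i)] If $\varphi_x$ exists, then $\Sigma_x(E+\ii\eta)$ has a real limit $\Sigma_x(E)$, and $(H-E)\varphi_x=(V_x-\Sigma_x(E))\delta_x$. Neither $\varphi_x$ nor $\Sigma_x(E)$ depends on $V_x$.
\item[(ii)] If $E$ is an atom of $\mu_x$, then $\varphi_x$ exists and $\Sigma_x(E)=V_x$.
\item[(iii)] Suppose that $E$ is not an eigenvalue, and that $\varphi$ in the domain of $H$ satisfies $\varphi(x)=1$ and $(H-E)\varphi\in\mathbb C\delta_x$. Then $\varphi_x$ exists and equals $\varphi$. In particular, $\varphi$ is real.
\end{enumerate}
The first follows from \eqref{schur}, the identity $\Im\Sigma_x=\eta\|G\delta_x/G_{xx}\|^2$, and the fact that $H$ is closed. The other two hold because $-\ii\eta G$ converges strongly to the projection onto $\ker(H-E)$; for (iii), use $G(H-E)\varphi=\varphi+\ii\eta G\varphi$. The next proposition is proven in Section \ref{ProofNoSolution}.

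\begin{prop}
\label{nosolution}
Under condition (2) of Theorem \ref{nopoint}, for every $E\in\R$ we have
\[
\P\big[\varphi_0\text{ exists and }\rho(\Sigma_0(E))>0\big]=0 .
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{nopoint}]
By stationarity, it suffices to show that $\mu$ almost surely has no atoms.

Assume condition (1), and suppose otherwise. Then for some $a$ and $M$, the atom $E_0$ exists with probability $\pi_0>0$. Fix $L>0$, let $B$ be a box of side $R$, and cover $[-M,M]$ by $m=\lceil2MR^d/L\rceil$ disjoint intervals of length at most $LR^{-d}$. Let $N_B$ be the number of $x\in B$ for which $E_x$ exists. By the Cauchy--Schwarz inequality, at least $N_B^2/m$ ordered pairs $(x,y)\in B^2$ have $E_x$ and $E_y$ in the same interval. Since $\E[N_B^2]\ge\pi_0^2R^{2d}$, we obtain
\begin{equation}
\label{pigeonhole}
\sum_{|y|\le R}\P\big[|E_0-E_y|\le LR^{-d}\big]\ge\frac{\pi_0^2R^d}{m}.
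\end{equation}
There is $L'$ such that $L|y|^{-d}\le L'\sigma_y$ for all but finitely many $y$. By Proposition \ref{finite}, the terms on the left side of \eqref{pigeonhole} are thus dominated by a summable sequence, uniformly in $R$. Letting $R\to\infty$ gives
\[
\sum_y\P[E_0=E_y]\ge\frac{\pi_0^2L}{2M}.
\]
The left side is finite by Proposition \ref{finite} and does not depend on $L$. This is a contradiction for large $L$.

Now assume condition (2). Let $\mathcal S$ be the set of $E$ for which $\varphi_0$ exists and $\rho(\Sigma_0(E))>0$. By Proposition \ref{nosolution} and Fubini's theorem, $|\mathcal S|=0$ almost surely. By (i), $\mathcal S$ does not depend on $V_0$, so \eqref{wegner} gives $\mu(\mathcal S)=0$ almost surely. Since $\rho(V_0)>0$ almost surely, (ii) shows that every atom of $\mu$ lies in $\mathcal S$.
\end{proof}

\subsection{Transport and Dimension}

The next two propositions are proven in Section \ref{Gaussian}. We write $G_{00}'=\partial_zG_{00}$. The Schwarz--Pick inequality states that $\eta|G_{00}'|\le u_0$, with equality when $\mu$ is a single atom.

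\begin{prop}
\label{mixing}
Under the assumptions of Theorem \ref{quantitative}, there is a constant $c>0$ such that, for all $\eta\in(0,1]$ and with $r=c\eta^{-1/(2s-d)}$,
\begin{align}
\label{escape}
\int_\R\E[\ell_0]\,dE&\ge c,\\
\label{defect}
\int_\R\E\bigg[u_0-\frac{\eta^2|G_{00}'|^2}{u_0}\bigg]\,dE&\ge c .
\end{align}
\end{prop}

\begin{prop}
\label{tail}
Under the assumptions of Theorem \ref{quantitative}, let $\eps>0$ and $a=2s/d-1+5\eps$. For all sufficiently small $\eta$ and all $E$, we have $\E\big[u_0\one_{u_0\ge\eta^{-a}}\big]\le C\eta^{\eps/2}$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{quantitative}]
Plancherel's theorem gives $\mathcal P_T(r)=\pi^{-1}\int\E[\ell_0]\,dE$ at $\eta=1/T$. So part (1) follows from \eqref{escape}.

For part (2), fix $H$ and set $f=u_0/\pi$. This is a probability density in $E$ and a harmonic function of $z$. Define
\[
S(\eta)=\int f\log f\,dE,\qquad D(\eta)=\frac1\pi\int\bigg(u_0-\frac{\eta^2|G_{00}'|^2}{u_0}\bigg)dE\ge0 .
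\]
The derivatives of $f$ of order $k\le2$ are bounded by $C\eta^{-k}f$. Since $\mu$ has a finite second moment, $\int f|\log f|\,dE$ is finite, and it is $O(\log\eta)$ as $\eta\to\infty$. Hence we may differentiate under the integral, and $S'(\eta)\to0$ as $\eta\to\infty$. We have $(\partial_E^2+\partial_\eta^2)(f\log f)=|G_{00}'|^2/(\pi u_0)$, and the term with $\partial_E^2$ integrates to zero. Therefore $S''(\eta)=\eta^{-2}(1-D(\eta))$. Also $S(1)\le0$, because $f\le1$ at $\eta=1$. Integrating twice gives
\[
S(\eta)\le\log\frac1\eta-\int_\eta^1\int_t^1\frac{D(t')}{t'^2}\,dt'\,dt,\qquad\eta\le1 .
\]
By \eqref{defect}, it follows that $\E[S(\eta)]\le(1-c)\log(1/\eta)+C$.

For any $E$ and $E'$ we have $f(E'+\ii\eta)\ge c\,\mu([E-\eta,E+\eta])\,\eta/((E'-E)^2+\eta^2)$. Insert this bound in
\[
S(\eta)=\iint\frac{\eta\,\log f(E'+\ii\eta)}{\pi((E'-E)^2+\eta^2)}\,dE'\,\mu(dE).
\]
The result is $\int\log\mu([E-\eta,E+\eta])\,\mu(dE)\le S(\eta)+\log\eta+C$, and part (2) follows.

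For part (3), let $\eta=2^{-k}$, and call a dyadic interval $I$ of length $\eta$ \emph{heavy} if $\mu(I)\ge2\eta^{1-a}$. By \eqref{interval}, we then have $u_0\ge\eta^{-a}$ on $I$ and $\mu(I)\le2\int_Iu_0\,dE$. By Proposition \ref{tail}, the heavy intervals in any fixed bounded set have expected total mass $O(2^{-k\eps/2})$. This is summable in $k$. So almost surely, $\mu$-almost every point lies in only finitely many heavy intervals. By the mass distribution principle, $\mu$ vanishes on sets of Hausdorff dimension less than $1-a$. We conclude by letting $\eps\to0$.
\end{proof}

\subsection{Singular Spectrum}

Our last proposition is proven in Section \ref{Fractional}.

\begin{prop}
\label{smallimaginary}
Let $H$ be as in Theorem \ref{singular}. There is an absolute constant $C_1$ such that the following holds for all sufficiently small $\lambda$, with $\theta=C_1\lambda\log(1/\lambda)$. There are $p\in[\frac14,\frac12)$ and $C=C(\lambda)$ such that
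\[
\E\big[\min(u_0,t)\big]\le Ct^p\eta^{p-\theta}\qquad\text{for all }E\in\R,\ \eta\in(0,1],\ t>0 .
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{singular}]
Take $\lambda_0$ so small that $8\theta<1$. Let $\eta=2^{-k}$, and call a dyadic interval $I$ of length $\eta$ \emph{light} if $\mu(I)\le\eta^{8\theta}$. By \eqref{interval}, we then have $\mu(I)\le2\int_I\min(u_0,\eta^{8\theta-1})\,dE$. By Proposition \ref{smallimaginary}, the light intervals in any fixed bounded set have expected total mass $O(\eta^{8\theta p-\theta})=O(2^{-k\theta})$. So almost surely, $\mu$-almost every point lies in only finitely many light intervals.

At most $2^{8\theta k}$ dyadic intervals of length $2^{-k}$ are not light. Hence $\mu$ is carried by a countable union of sets of upper box dimension at most $8\theta$, and so by a set of packing dimension at most $8\theta<1$. By stationarity, the same holds for every $\mu_x$, so the spectrum is singular. It is continuous by Theorem \ref{nopoint}.
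\end{proof}

\section{Counting Resonances}
\label{Resonances}

This section contains the proofs of Propositions \ref{finite} and \ref{nosolution}. Since the $\xi_{xy}$ are not constant, we may fix $b>0$ such that
\begin{equation}
\label{anticoncentration}
\P\big[|\xi_{xy}-t|\ge b\big]\ge b\qquad\text{for all }t\in\R .
\end{equation}

\subsection{A Deterministic Bound}

We measure the hybridization of $0$ and $y$ by
\[
q(y)=\sup_{E\in\R,\ \eta>0}\eta\,\big|G_{0y}(E+\ii\eta)\big| .
\]
The maximizing $z$ may depend on $y$, so the Ward identity does not bound the number of $y$ for which $q(y)$ is large. The following lemma does.

\begin{lem}
\label{counting}
For any self-adjoint $H$ and any $\delta\in(0,1)$, at most $C\delta^{-4}$ sites $y$ satisfy $q(y)\ge\delta$. Here $C$ is an absolute constant.
\end{lem}

\begin{proof}
Let $\Pi_t$ be the spectral projection of $H$ onto $(-\infty,t]$. Then $\eta G=\int\eta(t-z)^{-2}\Pi_t\,dt$, and $\int\eta|t-z|^{-2}dt=\pi$. Hence $q(y)\le\pi\sup_t|\langle\delta_y,\Pi_t\delta_0\rangle|$.

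If $F$ is the distribution function of $\mu$, then $\|\Pi_t\delta_0-\Pi_{t'}\delta_0\|^2=|F(t)-F(t')|$. Put $\eps=\delta/(4\pi)$, and divide $[0,1]$ into $\lceil\eps^{-2}\rceil$ equal intervals. For each of them that meets the range of $F$, choose a point $t_j$ with $F(t_j)$ in that interval. Then every $\Pi_t\delta_0$ lies within distance $\eps$ of some $\Pi_{t_j}\delta_0$. If $q(y)\ge\delta$, it follows that $|\langle\delta_y,\Pi_{t_j}\delta_0\rangle|\ge\eps$ for some $j$. For each $j$, at most $\eps^{-2}$ sites $y$ have this property.
\end{proof}

\subsection{Proof of Proposition \ref{finite}}
\label{ProofFinite}

Fix $y$ with $\sigma_y>0$. Let $\widetilde H$ be obtained from $H$ by replacing $\xi_{0y}$ with an independent copy, and mark the quantities associated with $\widetilde H$ by a tilde. Suppose that
\begin{equation}
\label{resonant}
|E_0-E_y|\le L\sigma_y\qquad\text{and}\qquad|\widetilde\xi_{0y}-\xi_{0y}|\ge b .
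\end{equation}
Set $\eta=|\widetilde H_{0y}-H_{0y}|\ge b\sigma_y$ and $z=E_0+\ii\eta$. The entries of $g=\eta G(z)$ and $\widetilde g=\eta\widetilde G(z)$ are bounded by one. The two atoms give
\[
|g_{00}|\ge a,\qquad|g_{yy}|\ge a',\qquad\text{where }a'=\frac{a}{1+L^2/b^2}.
\]
The resolvent identity gives
\[
\widetilde g_{00}-g_{00}=\pm\big(\widetilde g_{00}g_{y0}+\widetilde g_{0y}g_{00}\big),\qquad
\widetilde g_{0y}-g_{0y}=\pm\big(\widetilde g_{00}g_{yy}+\widetilde g_{0y}g_{0y}\big).
\]

Let $\delta=aa'/8$, and suppose that $|g_{0y}|$ and $|\widetilde g_{0y}|$ are both less than $\delta$. The first identity gives $|\widetilde g_{00}|\ge a-2\delta\ge a/2$. The second gives $|\widetilde g_{00}g_{yy}|\le3\delta$. Together they give $aa'/2\le3aa'/8$, which is false. So \eqref{resonant} implies $\max(q(y),\widetilde q(y))\ge\delta$.

Since $\widetilde H$ has the same law as $H$, we deduce from \eqref{anticoncentration} that
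\[
b\,\P\big[|E_0-E_y|\le L\sigma_y\big]\le2\,\P[q(y)\ge\delta].
\]
By Lemma \ref{counting}, the sum of the right side over $y$ is at most $C\delta^{-4}$. \qed

\subsection{Proof of Proposition \ref{nosolution}}
\label{ProofNoSolution}

Suppose that the probability is positive for some $E$, and abbreviate $\Sigma_x=\Sigma_x(E)$. Because $\rho$ is lower semicontinuous, there are a number $M$ and a compact interval $J$ such that $\rho\ge c_0>0$ on a neighborhood of $J$, and such that the event
\[
\mathcal A_x=\big\{\varphi_x\text{ exists},\ \|\varphi_x\|\le M,\ \Sigma_x\in J\big\}
\]
has probability $\pi_0>0$. Translations act on the independent variables $(V,\xi)$ in a mixing way, so $\P[\mathcal A_0\cap\mathcal A_y]\to\pi_0^2$ as $|y|\to\infty$. On $\mathcal A_0$ we have $\varphi_0(y)\to0$. By stationarity, $\one_{\mathcal A_y}\varphi_y(0)\to0$ in probability as well.

Choose $M'$ with $\P[|V_0|>M']\le\pi_0^2/4$, and let $\eps\in(0,\frac14)$ be small. For all large $|y|$, the event
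\[
\mathcal B_y=\mathcal A_0\cap\mathcal A_y\cap\big\{|V_y|\le M',\ |\varphi_0(y)|\le\eps,\ |\varphi_y(0)|\le\eps,\ \sigma_y|\xi_{0y}|\le\eps\big\}
\]
has probability at least $\pi_0^2/2$. On this event, let $N=1-\varphi_0(y)\varphi_y(0)$ and define
\[
\chi_0=N^{-1}\big(\varphi_0-\varphi_0(y)\varphi_y\big),\qquad\chi_y=N^{-1}\big(\varphi_y-\varphi_y(0)\varphi_0\big).
\]
These vectors have norm at most $2M$, they agree with $\delta_0$ and $\delta_y$ respectively on $\{0,y\}$, and $H-E$ maps them to vectors supported on $\{0,y\}$. By (i), the values at $y$ of $(H-E)\chi_0$ and $(H-E)\chi_y$ are the real numbers
\[
\beta=-N^{-1}\varphi_0(y)(V_y-\Sigma_y),\qquad\gamma=N^{-1}(V_y-\Sigma_y).
\]
Thus $|\beta|\le C\eps$, and $V_y-\gamma$ lies within distance $C\eps$ of $J$, where $C$ does not depend on $\eps$.

Now let $\widetilde H$ be obtained from $H$ by resampling $\xi_{0y}$ and $V_y$. For $\zeta\in\R$, the vector $(\widetilde H-E)(\chi_0+\zeta\chi_y)$ is supported on $\{0,y\}$. Its value at $y$ is $\widetilde\beta+\zeta\widetilde\gamma$, where
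\[
\widetilde\beta=\beta+\sigma_y(\widetilde\xi_{0y}-\xi_{0y}),\qquad\widetilde\gamma=\widetilde V_y-(V_y-\gamma).
\]
Assume $\sigma_y>0$, and condition on $H$. By \eqref{anticoncentration} and because $\sigma_y\to0$, we have $b\sigma_y\le|\widetilde\beta|\le C\eps$ with probability at least $b/2$ when $|y|$ is large. Given this, and provided that $\eps$ is small, we have $|\widetilde\beta|\le\widetilde\gamma\le2|\widetilde\beta|$ with probability at least $c_0b\sigma_y$.

In that case take $\zeta=-\widetilde\beta/\widetilde\gamma$, so that $\frac12\le|\zeta|\le1$. By (iii), we have $\widetilde\varphi_0=\chi_0+\zeta\chi_y$ almost surely. Since $\widetilde H$ has the same law as $H$, we conclude that
\[
\P\Big[\varphi_0\text{ exists},\ \|\varphi_0\|\le4M,\ |\varphi_0(y)|\ge\tfrac12\Big]\ge c\,\sigma_y\qquad\text{for all large }|y| .
\]
The sum of the left side over $y$ is at most $64M^2$. This contradicts $\sum_y\sigma_y=\infty$. \qed

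\section{Regularization by the Small Entries}
\label{Gaussian}

We now prove Propositions \ref{mixing} and \ref{tail}, working under the assumptions of Theorem \ref{quantitative} with $\eta\le1$. Section \ref{Component} introduces the Gaussian component. Sections \ref{Densities} and \ref{Reverse} bound the local density of states and the derivatives of the resolvent. The last three subsections contain the proofs of the propositions.

\subsection{The Gaussian Component}
\label{Component}

For an integer $R\ge1$, define
\[
n=R^d,\qquad\tau=\lambda R^{-s},\qquad\kappa=\frac{\tau^2n}\eta,\qquad w(x)=\prod_{i=1}^d\Big(1-\frac{|x_i|}R\Big)_+ .
\]
If $B$ is a box of side $R$, then $w(x)=n^{-1}|B\cap(B+x)|$. Thus $w$ is positive definite and $\sum_xw(x)=n$. The local average of a field $f$ is denoted by
\[
[f]_x=\frac1n\sum_yw(x-y)f_y .
\]

For a pair $e=\{x,y\}$ of distinct sites, let $w_e=w(x-y)$ and $\mathsf E_e=\delta_x\delta_y^{\mathsf T}+\delta_y\delta_x^{\mathsf T}$. Since $\sigma_{x-y}^2\ge\tau^2w_e$, we may write
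\begin{equation}
\label{decomposition}
H=H^\circ+\tau\sum_e\sqrt{w_e}\,g_e\mathsf E_e,
\end{equation}
where the $g_e$ are independent standard Gaussian variables, independent of $H^\circ$. The second term has variance $t\approx\tau^2n$ per row, so $\kappa$ compares this variance with the resolution $\eta$.

Let $\partial_e$ be the derivative in the direction $\mathsf E_e$, so that $\partial_eG=-G\mathsf E_eG$. For a vector-valued function $Y$ of $H$, the gradient and Hessian with respect to $g$ have norms
\[
|\nabla Y|^2=\tau^2\sum_ew_e\|\partial_eY\|^2,\qquad|\nabla^2Y|^2=\tau^4\sum_{e,e'}w_ew_{e'}\|\partial_e\partial_{e'}Y\|^2 .
\]
Fix $M$ with $\E[\mu([-M,M])]\ge\frac12$. We set $\mathcal I=[-M-1,M+1]$ and $\EI[\,\cdot\,]=\int_{\mathcal I}\E[\,\cdot\,]\,dE$. The constants in the next two subsections do not depend on $R$.

\subsection{The Local Density of States}
\label{Densities}

Let $A=\Im G$, which is a real symmetric operator with $0\le A\le\eta^{-1}$. Define $v_x=\eta(A^2)_{xx}$, and observe that $0\le v_x\le u_x$. The following lemma takes the place of a local law. The proof of its first part follows Combes, Germinet, and Klein \cite{CGK09}.

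\begin{lem}
\label{density}
Suppose that $n\eta\ge1$. There are constants $c_0,C>0$ such that the following hold.
\begin{enumerate}
\item For $k\in\{0,1,2\}$ and $r\ge0$, we have $\E\big[u_0[u]_0^k\big]\le C$ and $\sum_{|y|\le r}\E[u_0u_y]\le C(r^d+\eta^{-1})$.
\item We have $\EI\big[u_0[u]_0\big]\ge\EI\big[u_0[v]_0\big]\ge c_0$.
\item For $\eps>0$, we have $\E\big[u_0\one_{[u]_0\le\eps}\big]\le C\eps$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $X=\eta\sum_yc_yu_y$, for finitely supported weights $c_y\in[0,1]$, and put $m=\eta\sum_yc_y$. Resampling $V_x$ changes $G$ by an operator of rank one and norm at most $2/\eta$, so it changes $X$ by at most $2$. The resampled value has the law of $X$ and does not depend on $V_x$. Hence \eqref{wegner} gives
\[
\E[u_xX^k]\le C\,\E\big[(X+2)^k\big].
\]
Multiplying by $\eta c_x$ and summing over $x$ gives $\E[X]\le Cm$ and $\E[X^2]\le Cm(m+1)$. So $\E[u_0X^k]\le C(m+1)^k$ for $k\le2$. The choices $c_y=w(y)$ and $c_y=\one_{|y|\le r}$ prove part (1).

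For part (2), stationarity gives
\[
\E\big[u_0[v]_0\big]\ge\E\big[v_0[v]_0\big]=\E\bigg[\Big(\frac1n\sum_{x\in B}v_x\Big)^2\bigg]\ge\E[v_0]^2 .
\]
Moreover, $\int_{\mathcal I}v_0\,dE\ge\mu([-M,M])\int_{-1}^1(1+t^2)^{-2}dt\ge\mu([-M,M])$. By the Cauchy--Schwarz inequality, we may take $c_0=(4|\mathcal I|)^{-1}$.

For part (3), let $U$ be the average of $u$ over a box $B'$ of side $\lceil R/2\rceil$. For $x\in B'$ we have $[u]_x\ge4^{-d}U$. Averaging over $x\in B'$ bounds the expectation in question by $\E[U\one_{U\le4^d\eps}]\le4^d\eps$.
\end{proof}

\subsection{A Reverse Poincar\'e Inequality}
\label{Reverse}

For any $\phi\in\ell^2(\Z^d)$ and $e=\{x,y\}$, we have $G\mathsf E_e\phi=\phi(x)G\delta_y+\phi(y)G\delta_x$. By \eqref{ward}, this implies
\begin{equation}
\label{onestep}
\tau^2\sum_ew_e\|G\mathsf E_e\phi\|^2\le2\kappa\sum_x|\phi(x)|^2[u]_x .
\end{equation}

\begin{lem}
\label{reverse}
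Suppose that $n\eta\ge1$. Let $F\colon\ell^2\setminus\{0\}\to\ell^2$ be smooth as a map between real Hilbert spaces, with $\|F(\phi)\|\le C\|\phi\|$, $\|DF(\phi)\|\le C$, and $\|D^2F(\phi)\|\le C\|\phi\|^{-1}$. Set $Y=F(\psi)$ and $P=\eta\,\EI[\|Y\|^2]$. Then
\[
\eta\,\EI\big[|\nabla Y|^2\big]\le C\sqrt{(\kappa+\kappa^2)P}.
\]
\end{lem}

\begin{proof}
First let only finitely many of the $g_e$ vary, with all other variables fixed. Let $a_k$ be the squared norm of the component of $Y$ of degree $k$ in the Hermite expansion. The Gaussian means of $\|Y\|^2$, $|\nabla Y|^2$, and $|\nabla^2Y|^2$ are then $\sum a_k$, $\sum ka_k$, and $\sum k(k-1)a_k$. Also $\sum ka_k\le(\sum a_k)^{1/2}(\sum k^2a_k)^{1/2}$. We integrate this inequality over $E$ and the remaining variables, apply the Cauchy--Schwarz inequality, and let the finite set increase. This yields
\begin{equation}
\label{hermite}
\EI\big[|\nabla Y|^2\big]\le\EI\big[\|Y\|^2\big]^{1/2}\,\EI\big[|\nabla Y|^2+|\nabla^2Y|^2\big]^{1/2}.
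\end{equation}
By the chain rule, $|\nabla Y|\le C|\nabla\psi|$ and $|\nabla^2Y|\le C|\nabla^2\psi|+C|\nabla\psi|^2/\|\psi\|$. It therefore suffices to show that
\begin{equation}
\label{derivatives}
\eta\,\E\big[|\nabla\psi|^2\big]\le C\kappa,\qquad
\eta\,\E\bigg[\frac{|\nabla\psi|^4}{\|\psi\|^2}\bigg]\le C\kappa^2,\qquad
\eta\,\E\big[|\nabla^2\psi|^2\big]\le C\kappa^2 .
\end{equation}

By \eqref{onestep}, we have $|\nabla\psi|^2\le2\kappa\sum_x|\psi(x)|^2[u]_x$. By the Cauchy--Schwarz inequality, we then have $|\nabla\psi|^4/\|\psi\|^2\le4\kappa^2\sum_x|\psi(x)|^2[u]_x^2$. The first two bounds in \eqref{derivatives} now follow from \eqref{transport} and part (1) of Lemma \ref{density}.

For the third, observe that $\partial_e\partial_{e'}\psi=G\mathsf E_eG\mathsf E_{e'}\psi+G\mathsf E_{e'}G\mathsf E_e\psi$. Let $f_y=\sum_x[u]_x|G_{xy}|^2$. Applying \eqref{onestep} with $\phi=G\mathsf E_{e'}\psi$ gives
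\[
|\nabla^2\psi|^2\le8\kappa\tau^2\sum_{e'}w_{e'}\sum_x[u]_x\big|(G\mathsf E_{e'}\psi)(x)\big|^2\le16\kappa^2\eta\sum_x|\psi(x)|^2[f]_x .
\]
By \eqref{transport} and stationarity,
\[
\eta\,\E\big[|\nabla^2\psi|^2\big]\le16\kappa^2\eta\,\E\big[u_0[f]_0\big]
=16\kappa^2\eta\,\E\Big[\sum_x|G_{0x}|^2[u]_0[u]_x\Big]\le16\kappa^2\,\E\big[u_0[u]_0^2\big].
\]
In the last step we used $2[u]_0[u]_x\le[u]_0^2+[u]_x^2$, \eqref{ward}, and \eqref{transport}. Lemma \ref{density} completes the proof.
\end{proof}

In the next two subsections we take $R=\lceil L\eta^{-1/(2s-d)}\rceil$, for a large constant $L\ge1$. Since $s\le d$ and $\eta\le1$, we then have
\begin{equation}
\label{scales}
n\eta\ge L^d,\qquad\kappa\ge\lambda^2(2L)^{d-2s}.
\end{equation}
For each of two functions $Y$, we will prove that
\begin{equation}
\label{goal}
\eta\,\EI\big[|\nabla Y|^2\big]\ge\kappa\Big(\frac{c_0}4-C\sqrt P\Big).
\end{equation}
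Combining this with Lemma \ref{reverse} gives $c_0/4\le C\sqrt P\,(1+\sqrt{1+\kappa^{-1}})$. By \eqref{scales}, it follows that $P\ge c$, with $c>0$ independent of $\eta$.

\subsection{Escape of the Wave Packet}

We prove \eqref{escape}. Let $r=\eps R$ for a small constant $\eps>0$, let $\Pi$ be the coordinate projection onto $\{x:|x|>r\}$, and let $Y=\Pi\psi$. Then $P=\EI[\ell_0]$, so it suffices to prove \eqref{goal}.

In $|\nabla Y|^2$ we keep only the pairs $e=\{x,y\}$ with $|x|\le r$ and $|y-x|>3r$. For such a pair, $|y|>2r$, so $\eta\|\Pi G\delta_y\|^2\ge u_y-\ell_y$. The inequality $\|\phi+\phi'\|^2\ge\frac12\|\phi\|^2-\|\phi'\|^2$ then gives
\[
\eta\|\partial_eY\|^2\ge\tfrac12|\psi(x)|^2(u_y-\ell_y)-|\psi(y)|^2u_x .
\]
We multiply by $\tau^2w_e$, sum over these pairs, and apply \eqref{transport}. This gives
\[
\eta\,\E\big[|\nabla Y|^2\big]\ge\frac{\tau^2}\eta\bigg(\frac12\sum_{|y|>3r}w(y)\,\E\big[(u_0-\ell_0)(u_y-\ell_y)\big]-n\,\E\big[\ell_0[u]_0\big]\bigg).
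\]
By stationarity, $\E[u_0[\ell]_0]=\E[\ell_0[u]_0]$. Using part (1) of Lemma \ref{density} to restore the terms with $|y|\le3r$, we obtain
\[
\eta\,\E\big[|\nabla Y|^2\big]\ge\kappa\Big(\frac12\E\big[u_0[u]_0\big]-C\eps^d-\frac C{n\eta}-2\,\E\big[\ell_0[u]_0\big]\Big).
\]
Now integrate over $\mathcal I$. The first term is at least $c_0/2$, by part (2) of Lemma \ref{density}. The next two total at most $c_0/4$ in absolute value if $\eps$ is small and $L$ is large. Finally, since $\ell_0\le u_0$,
\[
\EI\big[\ell_0[u]_0\big]\le P^{1/2}\,\EI\big[u_0[u]_0^2\big]^{1/2}\le C\sqrt P .
\]
This proves \eqref{goal}, and hence \eqref{escape}. \qed

\subsection{Splitting of the Spectral Measure}

We prove \eqref{defect}. Let $Y$ be the component of $\overline\psi$ orthogonal to $\psi$, that is,
\[
Y=\overline\psi-\omega\psi,\qquad\omega=\frac{\langle\psi,\overline\psi\rangle}{\|\psi\|^2}.
\]
As a function of $\psi$, this is homogeneous of degree one, with bounded derivatives on the unit sphere. So Lemma \ref{reverse} applies. Since $G_{00}'=\sum_x\psi(x)^2$ and $\eta\|\psi\|^2=u_0$, we have $|\omega|=\eta|G_{00}'|/u_0\le1$ and
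\[
\eta\|Y\|^2=u_0\big(1-|\omega|^2\big)=u_0-\frac{\eta^2|G_{00}'|^2}{u_0}.
\]
It again suffices to prove \eqref{goal}.

Let $\Pi$ now be the projection onto the orthogonal complement of $\psi$. It annihilates the term of $\partial_eY$ in which the derivative falls on $\omega$. Therefore
\[
\Pi\,\partial_eY=\Pi\big(-\overline G\mathsf E_e\overline\psi+\omega G\mathsf E_e\psi\big)=\Pi\big(2\ii A\mathsf E_e\overline\psi-G\mathsf E_eY\big),
\]
and so
\begin{equation}
\label{threeterms}
\|\partial_eY\|^2\ge2\|A\mathsf E_e\overline\psi\|^2-2\,\frac{|\langle\psi,A\mathsf E_e\overline\psi\rangle|^2}{\|\psi\|^2}-\|G\mathsf E_eY\|^2 .
\end{equation}

We sum the three terms separately. For the first,
\[
\sum_ew_e\|A\mathsf E_e\overline\psi\|^2=\sum_{x,y}w(x-y)\Big(|\psi(x)|^2(A^2)_{yy}+\psi(x)\overline{\psi(y)}(A^2)_{xy}\Big)-2\sum_x|\psi(x)|^2(A^2)_{xx}.
\]
The matrix $\{w(x-y)(A^2)_{xy}\}$ is nonnegative definite by the Schur product theorem. Hence
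\[
\sum_ew_e\|A\mathsf E_e\overline\psi\|^2\ge\frac n\eta\sum_x|\psi(x)|^2[v]_x-\frac{2\|\psi\|^2}{\eta^2}.
\]
For the second term of \eqref{threeterms}, the bound $w\le1$ gives
\[
\sum_ew_e\frac{|\langle\psi,A\mathsf E_e\overline\psi\rangle|^2}{\|\psi\|^2}\le2\|A\psi\|^2\le\frac{2\|\psi\|^2}{\eta^2}.
\]
For the third we use \eqref{onestep}. Combining these bounds with \eqref{transport} and the identity $\tau^2/\eta^2=\kappa/(n\eta)$, we obtain
\[
\eta\,\E\big[|\nabla Y|^2\big]\ge\kappa\bigg(2\,\E\big[u_0[v]_0\big]-\frac{8\,\E[u_0]}{n\eta}-2\eta\,\E\Big[\sum_x|Y(x)|^2[u]_x\Big]\bigg).
\]

Integrate over $\mathcal I$. By Lemma \ref{density} and \eqref{scales}, the first two terms contribute at least $c_0$ if $L$ is large. Since $|Y(x)|\le2|\psi(x)|$, the Cauchy--Schwarz inequality and \eqref{transport} give
\[
\eta\,\EI\Big[\sum_x|Y(x)|^2[u]_x\Big]\le2P^{1/2}\,\EI\big[u_0[u]_0^2\big]^{1/2}\le C\sqrt P .
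\]
This proves \eqref{goal}, and completes the proof of Proposition \ref{mixing}. \qed

\subsection{Proof of Proposition \ref{tail}}

As in \cite{ALY}, we bound the imaginary part of the Schur complement from below through a Laplace transform. Take $R=\lceil\eta^{-(1+2\eps)/d}\rceil$, and define
\[
Q=\big\langle h_0,(\Im G^{(0)})h_0\big\rangle,\qquad Z=\sum_{y\ne0}w(y)\Im G^{(0)}_{yy}.
\]
By \eqref{schur}, we have $u_0\le1/Q$. Given $G^{(0)}$, the variable $Q$ is the squared norm of a Gaussian vector. Its covariance has eigenvalues $a_j$ satisfying $\sum_ja_j=\sum_y\sigma_y^2\Im G^{(0)}_{yy}\ge\tau^2Z$. Whatever the mean of this vector, for $t>0$ we have
\[
\E\big[e^{-tQ}\,\big|\,G^{(0)}\big]\le\prod_j(1+2ta_j)^{-1/2}\le(1+2t\tau^2Z)^{-1/2}.
\]
The choice $t=(\eta^\eps\tau^2Z)^{-1}$ gives $\P[Q\le\eta^\eps\tau^2Z]\le C\eta^{\eps/2}$. This event does not depend on $V_0$, so by \eqref{wegner} it contributes at most $C\eta^{\eps/2}$ to $\E[u_0]$. By part (3) of Lemma \ref{density}, the event $[u]_0\le\eta^\eps$ contributes at most $C\eta^\eps$.

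It remains to check that $u_0<\eta^{-a}$ off these two events. Extended by zero, $G^{(0)}$ differs from $G$ by an operator of rank one and norm at most $2/\eta$. Hence $Z\ge n\eta^\eps-2/\eta\ge n\eta^\eps/2$ for small $\eta$. Since $\tau^2n=\lambda^2n^{1-2s/d}\ge c\,\eta^{2s/d-1+2\eps}$, we obtain
\[
u_0\le\frac1Q\le\frac2{\eta^{2\eps}\tau^2n}\le C\eta^{-(2s/d-1)-4\eps}<\eta^{-a}
\]
for small $\eta$. \qed

\section{Fractional Moments at the Critical Exponent}
\label{Fractional}

We turn to Proposition \ref{smallimaginary}. In this section $H$ is as in Theorem \ref{singular}, and all constants are absolute unless a dependence on $\lambda$ is displayed.

\subsection{An A Priori Estimate}

\begin{lem}
\label{cauchy}
Let $V$ be a $k\times k$ diagonal matrix with independent standard Cauchy entries. Let $D$ be a deterministic matrix such that $\Gamma=-\Im D$ is positive definite, and set $\mathsf G=(V+D)^{-1}$. For $\frac14\le p<\frac12$, we have
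\[
\E\big[(\Tr\Im\mathsf G)^p\big]\le\frac C{1-2p}\,(k\Tr\Gamma)^p .
\]
\end{lem}

\begin{proof}
Fix a nonzero $\phi\in\mathbb C^k$. As a function of the entries of $V$ in the closed lower half plane, $f=-\ii\langle\phi,\mathsf G\phi\rangle$ is bounded and holomorphic, and it has positive real part. The Cauchy law is the harmonic measure of this half plane seen from $-\ii$. So $\E[f^{2p}]$ equals the value of $f^{2p}$ at $V=-\ii$, which has modulus at most $\|\phi\|^{4p}$. Since $\Re f^{2p}\ge\cos(\pi p)|f|^{2p}$, it follows that $\E[|f|^{2p}]\le\|\phi\|^{4p}/\cos(\pi p)$. Polarization for unit vectors, followed by scaling, gives
\begin{equation}
\label{isotropic}
\E\big[|\langle\phi,\mathsf G\phi'\rangle|^{2p}\big]\le\frac C{1-2p}\|\phi\|^{2p}\|\phi'\|^{2p}\qquad\text{for all }\phi,\phi'\in\mathbb C^k .
\end{equation}

Let $g$ and $g'$ be independent standard complex Gaussian vectors. For any matrix $W$, the singular value decomposition and the concavity of $t\mapsto t^p$ give
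\[
\E\big[|\langle g,Wg'\rangle|^{2p}\big]=\E\big[|g_1|^{2p}\big]\,\E\big[\|Wg'\|^{2p}\big]\ge\E\big[|g_1|^{2p}\big]^2\|W\|_{\HS}^{2p}\ge c\|W\|_{\HS}^{2p}.
\]
We take $W=\mathsf G\Gamma^{1/2}$, for which $\|W\|_{\HS}^2=\Tr\mathsf G\Gamma\mathsf G^*=\Tr\Im\mathsf G$. Now apply \eqref{isotropic} with $\phi=g$ and $\phi'=\Gamma^{1/2}g'$. The lemma follows, since $\E[\|g\|^{2p}\|\Gamma^{1/2}g'\|^{2p}]\le(k\Tr\Gamma)^p$.
\end{proof}

\subsection{Proof of Proposition \ref{smallimaginary}}

Define $p$ by $2p=1-1/\log(1/\lambda)$. For small $\lambda$ we have $p\in[\frac14,\frac12)$ and $\lambda^{2p}=e\lambda$. For a finite set $\Lambda\subset\Z$, let $G^\Lambda$ be the resolvent of the restriction of $H$ to $\Lambda$. Fix $z$ with $\eta\le1$, and for $k\ge0$ define
\[
y_k=2^{-2kp}\sup_{\Lambda,B}\E\bigg[\Big(\sum_{x\in B\cap\Lambda}\Im G^\Lambda_{xx}\Big)^p\bigg],
\]
where $\Lambda$ ranges over finite sets and $B$ over intervals of $2^k$ sites. By \eqref{wegner} and Jensen's inequality,
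\begin{equation}
\label{trivial}
y_k\le2^{-kp}.
\end{equation}

Fix such $\Lambda$ and $B$. Let $h$ be the block of $H$ with rows in $B\cap\Lambda$ and columns in $\Lambda\setminus B$. By the Schur complement formula, the block of $G^\Lambda$ on $B\cap\Lambda$ has the form $(V+D)^{-1}$. Here $D$ does not depend on the potential in $B$, and
\[
\Gamma=-\Im D=\eta+h\big(\Im G^{\Lambda\setminus B}\big)h^{\mathsf T}.
\]
The entries of $h$ are centered, mutually independent, and independent of $G^{\Lambda\setminus B}$. Hence
\[
\E\big[\Tr\Gamma\,\big|\,G^{\Lambda\setminus B}\big]\le2^k\eta+\lambda^2\sum_{y\in\Lambda\setminus B}\Im G^{\Lambda\setminus B}_{yy}\sum_{x\in B}\frac1{|x-y|^2}.
\]
The sites $y$ whose distance to $B$ lies in $[2^m,2^{m+1})$ form two intervals of $2^m$ sites. For them, the inner sum is at most $2\min(2^{-m},2^{k-2m})$. By Jensen's inequality and the subadditivity of $t\mapsto t^p$,
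\begin{equation}
\label{gammabound}
\E\big[(\Tr\Gamma)^p\big]\le2^{kp}\Big(\eta^p+C\lambda\sum_{m\ge0}\min\big(2^{(m-k)p},1\big)\,y_m\Big).
\end{equation}
We insert this in Lemma \ref{cauchy} and take the supremum over $\Lambda$ and $B$. With $\eps=\lambda\log(1/\lambda)$, the result is
\begin{equation}
\label{recursion}
y_k\le C(\lambda)\eta^p+C\eps\sum_{m\ge0}\min\big(2^{(m-k)p},1\big)\,y_m .
\end{equation}

To solve this inequality, let $N=\lceil\log_2(1/\eta)\rceil$ and $\theta=C_1\eps$, where $\lambda$ is so small that $\theta\le\frac18$. Put $Z=\max_{k\le N}2^{-\theta(N-k)}y_k$. By \eqref{trivial}, we have $\sum_{m>N}y_m\le C\eta^p$. For $k\le N$,
\[
\sum_{m\le N}\min\big(2^{(m-k)p},1\big)\,y_m\le2^{\theta(N-k)}Z\Big(\sum_{j\ge0}2^{-(p-\theta)j}+\sum_{j\ge1}2^{-\theta j}\Big)\le\frac C\theta\,2^{\theta(N-k)}Z .
\]
Thus \eqref{recursion} gives $Z\le C(\lambda)\eta^p+(C/C_1)Z$. We choose $C_1=2C$ and conclude that $Z\le C(\lambda)\eta^p$. Consequently $\sum_my_m\le C(\lambda)\eta^{p-\theta}$.

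Finally, take $B=\{0\}$. Then $\Gamma$ is a positive number, and \eqref{gammabound} gives $\E[\Gamma^p]\le C(\lambda)\eta^{p-\theta}$. We have $\Im G^\Lambda_{00}=\Gamma/((V_0+\Re D)^2+\Gamma^2)$, and $\int\min(\Gamma v^{-2},t)\,dv=4\sqrt{t\Gamma}$. Therefore
\[
\E_0\big[\min(\Im G^\Lambda_{00},t)\big]\le C\min\big(1,\sqrt{t\Gamma}\big)\le C(t\Gamma)^p .
\]
Taking expectations proves the proposition for $G^\Lambda$, uniformly in $\Lambda$. It follows for $G$ by Lemma \ref{esa} and dominated convergence. \qed

\appendix

\section{Self-Adjointness}
\label{SelfAdjoint}

\begin{lem}
\label{esa}
Almost surely, $H$ is essentially self-adjoint on the finitely supported vectors. Its restrictions to the boxes $\Lambda=[-L,L]^d$ converge to it in the strong resolvent sense as $L\to\infty$.
\end{lem}

\begin{proof}
Almost surely every row of $H$ is square summable, so $H$ is a symmetric operator on the finitely supported vectors. Since it is real, it suffices to show that the projection $\Pi$ onto the orthogonal complement of the range of $H+\ii$ vanishes.

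Let $H_\Lambda$ be the restriction of $H$ to $\Lambda$. The identity $\Pi(H+\ii)\one_\Lambda=0$ can be written as $\Pi\one_\Lambda(H_\Lambda+\ii)=-\Pi\one_{\Lambda^c}H\one_\Lambda$. Since $\|(H_\Lambda+\ii)^{-1}\|\le1$, we get
\[
\sum_{x\in\Lambda}\Pi_{xx}=\|\Pi\one_\Lambda\|_{\HS}^2\le\sum_{x\in\Lambda}\sum_{y\notin\Lambda}H_{xy}^2 .
\]
By stationarity, the left side has expectation $|\Lambda|\,\E[\Pi_{00}]$. The right side has expectation $o(|\Lambda|)$, because $\sum_{y\ne0}\E[H_{0y}^2]<\infty$. Hence $\Pi=0$ almost surely.

The second claim holds because $\one_\Lambda H\one_\Lambda\phi\to H\phi$ for every $\phi$ in the core of finitely supported vectors; see \cite[Theorem VIII.25]{RS80}.
\end{proof}

\end{document}
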